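\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem{example}[equation]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cone}{\operatorname{cone}}
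\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Stability of exceptional bundles]{On the stability of exceptional bundles\\ on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every exceptional vector bundle on a complex projective space is slope stable. This was known in dimension at most three, and for special families such as Steiner bundles in higher dimensions. The proof uses a quantum affine algebra that preserves the superpotential of the polynomial ring. Harder--Narasimhan filtrations are invariant under this quantum symmetry, whereas exceptional bundles turn out to be irreducible under it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\CC$ and write $X=\PP^{n-1}$. The aim of this paper is to decide whether the exceptional bundles on $X$ are stable. A vector bundle $F$ is {\it exceptional} if $\End(F)=\CC$ and $\Ext^i(F,F)=0$ for $i>0$. It is {\it slope stable} if $\mu(U)<\mu(F)$ for every nonzero subsheaf $U$ of smaller rank, where $\mu$ is degree divided by rank.

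\medbreak On $\PP^2$, exceptional bundles are stable and they govern all moduli of sheaves \cite{DLP,GR}. Zube proved stability on $\PP^3$ by restricting to a quartic surface \cite{Zube}. Both proofs depend on Serre duality on a surface, and the problem has remained open in higher dimensions; see \cite{Brambilla}. Stability is known there for exceptional Steiner bundles \cite{Brambilla}, and stable Steiner bundles are described in \cite{CHS}. To our knowledge it was not known even for the {\it constructive} bundles, those obtained from line bundles by mutations. We settle the problem in all dimensions.

\begin{theorem}[Section~\ref{sec:end}]\label{T:main}
Let $n\ge4$, and let $F$ be an exceptional vector bundle on $\PP^{n-1}$.
\begin{enumerate}
\item[(a)] If $U$ is a nonzero proper subsheaf of $F$, then $\Hom(U,F/U)\neq0$.
\item[(b)] The bundle $F$ is slope stable.
\end{enumerate}
\end{theorem}

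An exceptional bundle is $SL_n$-equivariant, and so is its Harder--Narasimhan filtration. This does not suffice, since the bundle can have invariant subbundles (Example~\ref{E:syz}). We therefore enlarge the symmetry to a quantum one. Quantum symmetries are studied by Chirvasitu, Walton, and Wang \cite{CWW}. They show that a Hopf algebra coacts on an $N$-Koszul Artin--Schelter regular algebra precisely when it preserves the line spanned by the superpotential. Their quantum groups attached to a pair of preregular forms include those of \cite{AST,Takeuchi}. When just one form of the pair is the signature form, these give noncommutative quantum groups that coact on the {\it commutative} polynomial ring. Our symmetry resembles an affine version of this example, in which the action on the variables depends on the degree. Theorem~\ref{T:main} then comes from the next result.

\begin{theorem}\label{T:intro2}
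Let $n\ge 4$, and let $U_q$ be the quantum affine algebra of $\mathfrak{sl}_n$.
\begin{enumerate}
\item[(a)] \textnormal{[Proposition~\ref{P:inv}]} A subsheaf $U$ of a $U_q$-equivariant sheaf $F$ with $\Hom(U,F/U)=0$ is equivariant.
\item[(b)] \textnormal{[Proposition~\ref{P:datum}, Theorem~\ref{T:simple}]} The members $E_i$ of a constructive helix are equivariant, and $\Hom(E_i,E_j)$ is a simple $U_q$-module for all $i<j$.
\item[(c)] \textnormal{[Theorem~\ref{T:constr}]} Every exceptional bundle on $X$ is constructive.
\end{enumerate}
\end{theorem}

For part (b), we show that mutations of helices are the reflections of duality data introduced by Kashiwara, Kim, Oh, and Park \cite{KKOP2}. Parts (a) and (b) already prove Theorem~\ref{T:main} for constructive bundles.

\medbreak For part (c), we use spherical twists to attach to an exceptional bundle a path in a punctured disc, and we use the Grothendieck ring of $U_q$ to show that the path is embedded. The ordinary Grothendieck group is not enough for such questions \cite{Eliseev}. Full exceptional collections on $\PP^3$ were classified in \cite{Polishchuk,NV}, and the use of a free group of spherical twists comes from \cite{NV}. Simplifying a spherical object by twists is in the spirit of \cite{BDL}. The link between embedded paths and a grading was found for zigzag algebras by Licata \cite{Licata}, building on \cite{Bessis}. Our Lemma~\ref{L:arc} is a form of McShane's analysis of the first self-intersection of a geodesic \cite{McShane}.

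\section{Helices and quantum affine algebras}\label{sec:back}

\begin{hypothesis}
From now on $n\geq 4$, and all congruences are modulo $n$.
\end{hypothesis}

\begin{definition}[constructive helix]
A {\it helix} is a sequence $(E_i)_{i\in\ZZ}$ with $E_{i-n}\cong E_i(-n)$ in which any $n$ consecutive terms form a full exceptional collection. Its {\it left mutation} at a residue class is the helix $(E'_i)$ given by
\[
E'_k=\ker\bigl(\Hom(E_k,E_{k+1})\otimes E_k\to E_{k+1}\bigr),\qquad E'_{k+1}=E_k
\]
for all $k$ in the class, the other terms being unchanged. A helix is {\it constructive} if it is obtained from $(\cO(i))$ by finitely many left mutations. Its terms are called {\it constructive bundles}.
\end{definition}

\begin{proposition}\cite{GR,Bondal,BP}\label{P:helix}
Let $(E_i)$ be a constructive helix.
\begin{enumerate}
\item[(a)] The $E_i$ are vector bundles, the evaluation maps above are surjective, and the natural map $\Hom(E_k,E_{k+1})^*\to\Hom(E'_k,E_k)$ is bijective.
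\item[(b)] The algebra $\bigoplus_{i\le j}\Hom(E_i,E_j)$ is Koszul. In particular, it is generated by the spaces $\Hom(E_i,E_{i+1})$. \qed
\end{enumerate}
\end{proposition}

Every braid is a positive braid times a power of the full twist, and the full twist acts on collections by tensoring with $\cO(\pm n)$, up to shifts. So every member of a collection in the braid group orbit of $(\cO,\dots,\cO(n-1))$ is a shift of a constructive bundle. This orbit contains $(\Omega^{n-1}(n-1),\dots,\Omega^1(1),\cO)$.

\begin{lemma}\label{L:comp}
In a constructive helix, the composition map
\[
\Hom(E_j,E_{j+1})\otimes\Hom(E_i,E_j)\to\Hom(E_i,E_{j+1})\qquad(i<j)
\]
is surjective, nonzero, and not injective.
\end{lemma}

\begin{proof}
It is surjective by Proposition~\ref{P:helix}(b). Its kernel is $\Hom(E_i,E'_j)$, for the mutation at the class of $j$. By Proposition~\ref{P:helix}(a), applied to both helices, $E_{j+1}$ and $E'_j$ are quotients of sums of copies of $E_i$. So the target and the kernel are nonzero.
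\end{proof}

We turn to the quantum affine algebra $U_q=U'_q(\widehat{\mathfrak{sl}}_n)$. Its ground field, the algebraic closure of $\CC(q)$, is abstractly isomorphic to $\CC$. We identify the two fields and fix compatible roots of $q$. The generators are $e_i,f_i,K_i^{\pm1}$ for $0\le i<n$, with
\[
\Delta(e_i)=e_i\otimes K_i^{-1}+1\otimes e_i,\qquad \Delta(f_i)=f_i\otimes1+K_i\otimes f_i .
\]

\begin{notation}
We follow \cite{KKOP2}.
\begin{itemize}
\item $\cC$ is the rigid monoidal category of finite-dimensional integrable $U_q$-modules. Its objects are graded by the weight lattice $\bigoplus_{a=1}^n\ZZ\varepsilon_a/\ZZ(\sum\varepsilon_a)$.
\item $\cD M$ is the right dual of $M$, with evaluation $M\otimes\cD M\to\one$.
\item A simple module $M$ is {\it real} if $M\otimes M$ is simple.
\item $M\nabla N$ is the head of $M\otimes N$.
\item $\dd(M,N)=\dd(N,M)\in\ZZ_{\ge0}$ is the R-matrix invariant of two simple modules defined in \cite{KKOP1}. It satisfies $\dd(\cD M,\cD N)=\dd(M,N)$.
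\item $W(z)$ is the vector representation. It has a basis $x_1,\dots,x_n$ of weights $\varepsilon_1,\dots,\varepsilon_n$, with $e_ix_{i+1}=x_i$ and $f_ix_i=x_{i+1}$ for $1\le i<n$, and with $e_0x_1=zx_n$ and $f_0x_n=z^{-1}x_1$.
\end{itemize}
\end{notation}

\begin{definition}[strong datum]
A {\it strong datum} (a strong duality datum of type $A_{n-1}$) is a sequence $L_1,\dots,L_{n-1}$ of real simple modules such that
\[
\dd(L_i,\cD^mL_j)=\begin{cases}1&\text{if $i=j$ and $m=\pm1$, or if $|i-j|=1$ and $m=0$,}\\0&\text{otherwise.}\end{cases}
\]
\end{definition}

These are the facts about $\cC$ that we need.

\begin{theorem}\label{T:KKOP}
Let $L,M,N$ be simple modules in $\cC$.
\begin{enumerate}
\item[(a)] \cite{KKOP1} Each simple subquotient $Q$ of $M\otimes N$ has $\dd(L,Q)\le\dd(L,M)+\dd(L,N)$.
\item[(b)] \cite{KKKO,KKOP1} If $M$ or $N$ is real, then $M\otimes N$ has simple head $M\nabla N$ and simple socle $N\nabla M$. It is simple if $\dd(M,N)=0$, and has length two if $\dd(M,N)=1$.
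\item[(c)] \cite[Section~5]{KKOP2} A strong datum remains strong if, for some $k$, we replace $L_k$ by $\cD^{-1}L_k$ and each neighbor $L_{k\pm1}$ by $L_{k\pm1}\nabla L_k$.
\item[(d)] \cite{AK} The module $W(z)$ is real and $\cD^2W(z)\cong W(q^{2n}z)$. We have $\dd(W(z),W(w))=1$ if $w/z=q^{\pm2}$, and $\dd(W(z),\cD W(w))=1$ if $w/z\in\{1,q^{-2n}\}$. For other ratios these numbers are $0$.
\item[(e)] \cite{FR} The Grothendieck ring of $\cC$ is the polynomial ring on the classes of the fundamental modules. \qed
\end{enumerate}
\end{theorem}

\section{The superpotential and equivariant sheaves}\label{sec:sym}

Let $V$ have basis $x_1,\dots,x_n$, let $S$ be its symmetric algebra, and take $X=\operatorname{Proj}S$. Put $W_j=W(q^{-2j})$. With $\ell$ denoting the number of inversions, consider the superpotential
\[
{\sf s}_j=\textstyle\sum_{\sigma\in S_n}(-q)^{\ell(\sigma)}\,x_{\sigma(1)}\otimes\cdots\otimes x_{\sigma(n)}\ \in\ W_j\otimes\cdots\otimes W_{j+n-1}.
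\]

\begin{lemma}\label{L:super}
The element ${\sf s}_j$ spans a trivial submodule.
\end{lemma}

\begin{proof}
Invariance under $U_q(\mathfrak{sl}_n)$ is the usual property of the quantum determinant. For $e_0$ and $f_0$, take $\sigma$ with $\sigma(a)=1$, $\sigma(b)=n$ and $a<b$. Pair it with the permutation in which these two values are exchanged, which has $2(b-a)-1$ more inversions. The parameters of the $a$-th and $b$-th factors satisfy $z_a=q^{2(b-a)}z_b$. Now $e_0$ sends the sum of the two terms to a basis tensor times $(-q)^{\ell(\sigma)}(q^{-1}z_a-q^{2(b-a)-1}z_b)=0$. For $f_0$ the coefficient is $(-q)^{\ell(\sigma)}(q^{-1}z_b^{-1}-q^{2(b-a)-1}z_a^{-1})=0$.
\end{proof}

For $0\le l-i\le n$, let $Y_{il}\subseteq W_i\otimes\cdots\otimes W_{l-1}$ be the span of the contractions of ${\sf s}_i$ with functionals on the remaining factors. Contraction with a right dual is a morphism in $\cC$, so $Y_{il}$ is a submodule. This is the argument by which \cite[Section~4]{CWW} passes from a superpotential to relations. In particular, $Y_{j,j+2}$ is spanned by the tensors $x_a\otimes x_b-q\,x_b\otimes x_a$ with $a<b$.

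We make these relations commutative by a cocycle twist, as in \cite{AST}.

\begin{definition}[$\omega$]
The formula $\langle\varepsilon_a,\varepsilon_b\rangle=(b-a)/n-\operatorname{sgn}(b-a)/2$ defines a bilinear form on the weight lattice. Let $\omega$ be the forgetful functor from $\cC$ to vector spaces, with the tensor structure
\[
\omega M\otimes\omega N\to\omega(M\otimes N),\qquad y\otimes y'\mapsto q^{\langle\lambda,\lambda'\rangle}y\otimes y'
\]
on vectors of weights $\lambda,\lambda'$. It is exact, faithful, and monoidal. We identify $V$ with $\omega W_j$ by $x_a\mapsto q^{-2aj/n}x_a$.
\end{definition}

\begin{lemma}\label{L:untwist}
The subspace $\omega Y_{il}\subseteq V^{\otimes(l-i)}$ consists of the antisymmetric tensors.
\end{lemma}

\begin{proof}
Inside $\omega W_j\otimes\omega W_{j+1}$, the space $\omega Y_{j,j+2}$ is spanned by the tensors $x_a\otimes x_b-q^{2(b-a)/n}x_b\otimes x_a$ with $a<b$. After the rescaling these are multiples of $x_a\otimes x_b-x_b\otimes x_a$. In general, $Y_{il}$ satisfies this condition in each pair of adjacent factors, and it has dimension $\binom n{l-i}$.
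\end{proof}

\begin{definition}[equivariant sheaf]
An {\it equivariant module} $M$ consists of objects $M_j\in\cC$, zero for $j\ll0$, and morphisms $M_j\otimes W_j\to M_{j+1}$ that are surjective for $j\gg0$ and whose composites kill $M_j\otimes Y_{j,j+2}$. By Lemma~\ref{L:untwist}, $\omega M$ is a finitely generated graded $S$-module. We call its sheaf $\widetilde M$ {\it equivariant}, and we identify modules that agree in large degrees.
\end{definition}

Kernels of morphisms of equivariant modules are equivariant. So is $N\otimes M$ for $N\in\cC$, and its sheaf is $\omega N\otimes\widetilde M$. The sheaf $\cO(i)$ is equivariant: take $M_j$ to be the quotient of $W_{-i}\otimes\cdots\otimes W_{j-1}$ by the relations.

The space $\Hom(\widetilde M,\widetilde M')$ consists of the families of linear maps $\omega M_j\to\omega M'_j$ that commute with the structure maps, for $j$ in a sufficiently long range of large degrees. It is therefore the kernel of a map built from the structure maps by tensor products and duals. Hence it equals $\omega[M,M']$ for a submodule $[M,M']$ of $\bigoplus_jM'_j\otimes\cD^{-1}M_j$. Evaluation $[M,M']\otimes M\to M'$ and composition are morphisms in $\cC$. The functor $[M,-]$ is left exact, and $[M,N\otimes M']\cong N\otimes[M,M']$. We also write $[F,F']$ for the module attached to two equivariant sheaves.

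\begin{proposition}\label{P:inv}
Let $F=\widetilde M$ be equivariant, and let $U\subseteq F$ be a subsheaf with $\Hom(U,F/U)=0$. Then $U$ is the sheaf of an equivariant submodule of $M$.
\end{proposition}

\begin{proof}
Let $N\subseteq\omega M$ be a graded $S$-submodule with sheaf $U$. By hypothesis, every $S$-linear map of degree zero from a truncation of $N$ to $\omega M/N$ vanishes in large degrees.

Let $h$ be a linear form on the weight lattice, acting by $h(\lambda)$ on vectors of weight $\lambda$. Then $h(mx_a)=h(m)x_a+h(\varepsilon_a)mx_a$, so $h$ induces an $S$-linear map $N\to\omega M/N$. Hence $N_j$ is a sum of weight spaces for $j\gg0$.

Next let $u$ be $e_iK_i$ or $f_i$, and let $\nu$ be its weight. We have $\Delta(u)=u\otimes1+K_i\otimes u$. For $m\in N_j$ with $j\gg 0$, the term $K_i\otimes u$ contributes an element of $N$. Taking the tensor structure of $\omega$ into account, we get
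\[
u(mx_a)\in q^{-\langle\nu,\varepsilon_a\rangle}u(m)x_a+N .
\]
So the map that sends $m$ of weight $\lambda$ to $q^{\langle\nu,\lambda\rangle}u(m)+N$ is $S$-linear. Thus $u(N_j)\subseteq N_j$ for $j\gg0$, and these $N_j$ are $U_q$-submodules.
\end{proof}

\section{The modules associated to a constructive helix}\label{sec:simple}

\begin{proposition}\label{P:datum}
The members of a constructive helix have equivariant structures such that the modules $L_i=[E_i,E_{i+1}]$ satisfy:
\begin{enumerate}
\item[(a)] $L_{i+n}\cong\cD^2L_i$ for all $i$;
\item[(b)] every window $(L_{a+1},\dots,L_{a+n-1})$ is a strong datum.
\end{enumerate}
\end{proposition}

\begin{proof}
For the helix $(\cO(i))$ we have $L_i=W_{-i-1}=W(q^{2i+2})$, and both claims follow from Theorem~\ref{T:KKOP}(d). Assume them for $(E_i)$, and mutate at the class of $k$. The bundle $E'_k$ is the kernel of $L_k\otimes E_k\to E_{k+1}$, so it is equivariant.

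By Theorem~\ref{T:KKOP}(b), the module $L_{i+1}\otimes L_i$ has length two. So Lemma~\ref{L:comp} shows that its composition map to $[E_i,E_{i+2}]$ has image $L_{i+1}\nabla L_i$ and kernel $L_i\nabla L_{i+1}$. It follows that
\[
L'_{k-1}=[E_{k-1},E'_k]\cong L_{k-1}\nabla L_k,\qquad L'_{k+1}=[E_k,E_{k+2}]\cong L_{k+1}\nabla L_k .
\]
The inclusion $E'_k\subset L_k\otimes E_k$ gives a morphism $\cD^{-1}L_k\to[E'_k,E_k]=L'_k$, which is bijective by Proposition~\ref{P:helix}(a). The modules $L_i$ with $i\not\equiv k-1,k,k+1$ do not change. These formulas commute with $\cD^2$, which proves (a).

If $a\not\equiv k$, the new window is obtained from the old one by the operation in Theorem~\ref{T:KKOP}(c). So it is strong. It remains to treat $(L'_{k+1},\dots,L'_{k+n-1})$. Strongness is a condition on at most two members at a time, and every pair other than the two ends also lies in the window with $a=k-1$ or $a=k+1$. For the ends, note that $L'_{k+n-1}\cong\cD^2L'_{k-1}$. As $n\geq4$, the modules $L'_{k-1}$ and $L'_{k+1}$ are non-adjacent members of the window with $a=k-2$. Therefore $\dd(L'_{k+1},\cD^mL'_{k+n-1})=0$ for all $m$.
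\end{proof}

\begin{theorem}\label{T:simple}
In a constructive helix, $[E_i,E_j]$ is simple for all $i<j$.
\end{theorem}

\begin{proof}
First, $\dd(L_i,L_l)=0$ whenever $|i-l|\ge2$. Indeed, choose $m$ so that $l'=l-mn$ satisfies $|i-l'|\le n/2$. Then $L_i$ and $L_{l'}$ lie in a common window, and $L_l\cong\cD^{2m}L_{l'}$.

We induct on $j$, starting from the simple module $L_i$. If $[E_i,E_j]$ is simple, then it is a simple quotient of $L_{j-1}\otimes[E_i,E_{j-1}]$. Repeated use of Theorem~\ref{T:KKOP}(a) gives
\[
\dd(L_j,[E_i,E_j])\le\textstyle\sum_{l=i}^{j-1}\dd(L_j,L_l)=1 .
\]
So $L_j\otimes[E_i,E_j]$ has length at most two. By Lemma~\ref{L:comp}, $[E_i,E_{j+1}]$ is a nonzero proper quotient of it, and hence is simple.
\end{proof}

\begin{corollary}\label{C:constr}
Let $E$ be a constructive bundle, and let $U\neq0$ be a subsheaf with $\Hom(U,E/U)=0$. Then $U=E$.
\end{corollary}

\begin{proof}
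For $m\gg0$, the bundle $E(-mn)$ is an earlier member of the same helix, it generates $E$, and it has a nonzero map to $U$. By Proposition~\ref{P:inv}, $[E(-mn),U]$ is a nonzero submodule of the simple module $[E(-mn),E]$. So every map $E(-mn)\to E$ has its image in $U$.
\end{proof}

\section{Spherical twists and exceptional bundles}\label{sec:twist}

This section uses only the classical group $G=SL_n$.

\begin{notation}\label{N:K}
Write $\Lambda^a=\Lambda^aV^*$.
\begin{itemize}
\item $\cK$ is the homotopy category of bounded complexes of finite sums of objects $P_i$ $(i\in\ZZ)$, where $\Hom(P_i,P_l)=\Lambda^{l-i}$ and composition is the exterior product.
\item $\langle m\rangle$ is the autoequivalence $P_i\mapsto P_{i+mn}$.
\item $\cH(A,B)$ is the complex $\bigoplus_m\Hom^\bullet(A,B\langle m\rangle)$.
\end{itemize}
\end{notation}

By Beilinson's theorem \cite{Beilinson}, the assignment $\Omega^{n-i}(n-i)\mapsto P_i$ identifies $D^b(X)$ with the full subcategory of $\cK$ generated by $P_1,\dots,P_n$. Composition into $\Lambda^n$ is a perfect pairing, so $\Hom^\bullet(A,B\langle1\rangle)$ is dual to $\Hom^\bullet(B,A)$. For $E,E'\in D^b(X)$ only $m=0,1$ contribute, and we obtain
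\begin{equation}\label{E:H}
H^*\cH(E,E')\cong\Ext^*(E,E')\oplus\Ext^*(E',E)^* .
\end{equation}

The objects $P_j$ are spherical in the graded sense. So for $1\le j\le n$ we have mutually inverse autoequivalences \cite{KS,ST}
\begin{align*}
T_j(A)&=\cone\Bigl(\textstyle\bigoplus_{i\equiv j}\Hom^\bullet(P_i,A)\otimes P_i\to A\Bigr),\\
T_j^{-1}(A)&=\cone\Bigl(A\to\textstyle\bigoplus_{i\equiv j}\Hom^\bullet(P_{i-n},A)\otimes P_i\Bigr)[-1],
\end{align*}
given by evaluation and coevaluation. They commute with $\langle1\rangle$, and $T_jP_j\cong P_{j-n}[1]$. Let the free group $\Gamma$ on $g_1,\dots,g_n$ act on isomorphism classes by $g_j\mapsto T_j$. Below, ``up to shifts'' refers to both $[1]$ and $\langle1\rangle$.

\begin{proposition}\label{P:descent}
Let $A\in\cK$ be a $G$-equivariant complex with $\dim H^*\cH(A,A)=2$. Then, up to shifts, $A\cong\gamma(P_j)$ for some $\gamma\in\Gamma$ and $1\le j\le n$.
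\end{proposition}

\begin{proof}
Since $G$ is reductive, we may take $A=\bigoplus_iA_i\otimes P_i$ to be minimal. Thus each $A_i$ is a graded $G$-module, and the differential $\delta$ has coefficients of positive exterior degree. We have
\[
\cH(A,A)=\textstyle\bigoplus_{i,l}\ \bigoplus_{e\equiv l-i}\Hom(A_i,A_l)\otimes\Lambda^e .
\]
Write $V^*=\CC\xi_+\oplus V'\oplus\CC\xi_-$, and let {\it weight} refer to the coroot that acts on these summands with weights $1,0,-1$. For $0<e<n$ the top weight of $\Lambda^e$ is $1$, with weight space $\xi_+\Lambda^{e-1}V'$. The modules $\Lambda^0$ and $\Lambda^n$ are trivial.

Let $d$ be the top weight of $\bigoplus A_i$, let $A^\pm$ be its spaces of weight $\pm d$, and put $a=\dim A^+$. An element $w\in G$ that fixes $V'$ and exchanges the lines $\CC\xi_\pm$ identifies $A^-$ with $A^+$. The group $G$ acts trivially on the two-dimensional space $H^*\cH(A,A)$. So every part of $\cH(A,A)$ of nonzero weight is acyclic. We induct on the pair $(d,a)$, ordered lexicographically.

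\smallskip
{\it Step 1: all $i$ with $A_i^+\ne0$ lie in one residue class.} The reduction of $\delta$ modulo $(\xi_+,\xi_-)$ preserves weights and commutes with $w$. Let $\delta^\pm$ be its restriction to $A^\pm$. The part of $\cH(A,A)$ of weight $2d+1$ is the sum of the spaces $\Hom(A_i^-,A_l^+)\otimes\xi_+\Lambda^{e-1}V'$ with $e\equiv l-i$ and $0<e<n$. Its differential is $\varphi\mapsto\delta^+\varphi\pm\varphi\delta^-$.

Suppose that $\delta^+\neq0$, and let $e\geq 1$ be the lowest exterior degree occurring in it. Choose a functional on $V'$ whose contraction $\partial$ does not kill this lowest component. Applying the derivation $\xi_+\partial$ to $(\delta^+)^2=0$ shows that $(\xi_+\partial\delta^+)\circ w$ is a cocycle of weight $2d+1$. It has a nonzero component of exterior degree $e$. But every coboundary of this weight has exterior degree at least $e+1$. This contradicts acyclicity.

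So $\delta^\pm=0$, and the acyclic complex of weight $2d+1$ is zero. Since $\Lambda^{e-1}V'\neq0$ for $0<e<n$, the claim follows. Let $j$ represent the residue class.

\smallskip
{\it Step 2: the case $d=0$.} Here $\bigoplus A_i=A^+$, and $\delta$ is a nilpotent operator $\eta$ on $A^+$ times a generator of $\Lambda^n$. So $\cH(A,A)$ is the two-term complex $\End(A^+)\to\End(A^+)$ given by the graded commutator with $\eta$. Its kernel must be one-dimensional. The kernel contains the identity, and also a rank one map $\varphi$ with $\eta\varphi=\varphi\eta=0$. Hence $a=1$, and $A$ is a shift of $P_j$.

\smallskip
{\it Step 3: the case $d>0$.} For $i\not\equiv j$ the weights of $A_i$ are at most $d-1$. So $\cH(P_j,A)$ has weights at most $d$. Filter its part of weight $\pm d$ according to whether the exterior degree is $0$, strictly between $0$ and $n$, or $n$. The three pieces are $A^\pm$, a complex $C^\pm$, and $A^\pm$ again. The differential induces maps
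\[
A^\pm\xrightarrow{\ f^\pm\ }H^*(C^\pm)\xrightarrow{\ g^\pm\ }A^\pm,\qquad g^\pm f^\pm=0,
\]
and $w$ identifies the two signs. Let $c=\dim H^*(C^+)$, and let $r$ and $s$ be the ranks of $f^+$ and $g^+$. Then $r+s\le c$.

Filter the part of $\cH(A,A)$ of weight $2d$ in the same way. A summand $\Hom(A_i,A_l)\otimes\Lambda^e$ reaches this weight only if $i\equiv j$ or $l\equiv j$. Using the duality between $\cH(A,P_j)$ and $\cH(P_j,A)$, we find that the first page of the spectral sequence is
\[
\Hom(A^-,A^+)\to\Hom(A^-,H^*C^+)\oplus\Hom(H^*C^-,A^+)\to\Hom(A^-,A^+).
\]
Up to signs, the maps are $\varphi\mapsto(f^+\varphi,\varphi g^-)$ and $(u,v)\mapsto g^+u+vf^-$. The first has kernel $\Hom(\coker g^-,\ker f^+)$, and the second has cokernel $\Hom(\ker f^-,\coker g^+)$. So both have rank $a^2-(a-r)(a-s)$. No later differential meets the middle column, so the sequence is exact in the middle. This gives $ac=a^2-(a-r)(a-s)$, that is,
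\[
a(c-r-s)+rs=0 .
\]
Therefore $r=c$ or $s=c$.

We claim that $c>0$. Take $i$ minimal and $l$ maximal with $A_i^-\neq0\neq A_l^+$, and put $m=(i-l)/n$. In the summand $\Hom^\bullet(A,A\langle m\rangle)$, the first column is nonzero and the third is zero. By acyclicity the second column is nonzero.

The twists $T_j^{\pm1}$ preserve the hypotheses on $A$, and they do not change $A_i$ for $i\not\equiv j$. In a minimal model of $T_jA$, the sum of the coefficients with $i\equiv j$ is the cohomology of the part of $\cH(P_j,A)$ of positive exterior degree. For $T_j^{-1}A$ it is the cohomology of the part of exterior degree less than $n$. In both cases the weights are at most $d$. The spaces of weight $d$ have dimensions $a+c-2s$ and $a+c-2r$, respectively. One of these numbers is $a-c<a$. So one of the twists lowers $(d,a)$, and the induction is complete.
\end{proof}

\begin{corollary}\label{C:path}
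Every exceptional bundle $F$ is isomorphic, up to shifts, to some $\gamma(P_j)$.
\end{corollary}

\begin{proof}
Since $F$ is rigid, it is isomorphic to each of its translates by $G$. Since it is also simple, a central extension of $G$ by $\CC^*$ acts on it. Such extensions split, so $F$ and its Beilinson complex are $G$-equivariant. Now use \eqref{E:H} and Proposition~\ref{P:descent}.
\end{proof}

\section{Exceptional bundles are constructive}\label{sec:arcs}

\begin{definition}[distinguished basis]
A basis $(y_1,\dots,y_n)$ of $\Gamma$ is {\it distinguished} if it is obtained from $(g_1,\dots,g_n)$ by the moves $(y_k,y_{k+1})\mapsto(y_ky_{k+1}y_k^{-1},y_k)$ and their inverses.
\end{definition}

Let $\tau\in\Gamma$ be conjugate to a generator. In a distinguished basis we can write $\tau=\gamma y_j\gamma^{-1}$, where $\gamma$ is reduced and does not end in $y_j^{\pm1}$. We call $\gamma y_j$ the {\it word of $\tau$} in this basis.

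\begin{lemma}\label{L:arc}
Suppose that $\tau$ belongs to no distinguished basis. Then for some distinguished basis and some $p\ge2$ and $1\le m<n$, the word of $\tau$ begins with
\[
(y_1\cdots y_m)^p\,y_l^{\pm1}\ \text{ where } l>m,\qquad\text{or with}\qquad(y_{m+1}\cdots y_n)^{-p}\,y_l^{\pm1}\ \text{ where } l\le m .
\]
\end{lemma}

\begin{proof}
Identify $\Gamma$ with the fundamental group of a disc $D$ with $n$ punctures, based at $b\in\partial D$, so that $g_1\cdots g_n$ is the boundary loop. The distinguished bases are those given by systems of disjoint embedded arcs from $b$ to the punctures \cite{Artin}. Give $D$ a hyperbolic metric with cusps and geodesic boundary. The loop $\tau$ follows a geodesic ray $\alpha$ from $b$ towards a cusp, circles the cusp, and returns. By hypothesis, $\alpha$ is not embedded.

Let $s_2$ be the first time at which $\alpha$ meets an earlier point $\alpha(s_1)$. Let $u\in\Gamma$ be the class of $\alpha|_{[0,s_2]}$ followed by the reverse of $\alpha|_{[0,s_1]}$. It is nontrivial and is represented by a simple loop. A reflection of $D$ exchanges the two conclusions, so we may assume that this loop is oriented like $\partial D$. Then $u=y_1\cdots y_m$ for some distinguished basis and some $m\geq1$.

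Embed the universal cover in the hyperbolic plane, and lift $\alpha$ to a ray $\tilde\alpha$ starting at a lift $\tilde b$ of $b$. Extend $\tilde\alpha$ to a complete geodesic $\lambda$, running from $\eta$ to $\xi$. Since $\tilde\alpha(s_2)=u\tilde\alpha(s_1)$, the lines $\lambda$ and $u\lambda$ cross. Hence $\eta$ and $\xi$ lie in the same component $I$ of the circle at infinity with the fixed points of $u$ removed. Orient $I$ so that $u$ moves points forward.

The plane is foliated by the geodesics orthogonal to the axis of $u$, or by those ending at its fixed point if $u$ is parabolic. The line $\lambda$ meets each leaf at most once, and it runs forward because $s_1<s_2$. Thus $\eta<u\eta<\xi$. The point $\eta$ lies in the open interval $J$ cut off by the boundary line through $\tilde b$. This interval contains no limit point of $\Gamma$, while $\xi$ is one. So $\xi$ lies in $I$ beyond $uJ$.

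Now cut $D$ along arcs dual to the $y_i$, running from the punctures to $\partial D$. This gives a fundamental polygon $\Pi$ containing $\tilde b$. Label the side shared with $y\Pi$ by $y$. Starting from $\tilde b$, the labels occur in the order $y_1,y_1^{-1},\dots,y_n,y_n^{-1}$. The tiles $u^py_1\cdots y_r\Pi$, for $p\in\ZZ$ and $0\le r<m$, form a chain joining the fixed points of $u$. For $r>0$ the chain enters a tile by the side $y_r^{-1}$ and leaves by the next side $y_{r+1}$. For $r=0$ it enters by $y_m^{-1}$ and leaves by $y_1$. So the only exits from the chain towards $I$ are the sides $y_l^{\pm1}$, $l>m$, of the tiles $u^p\Pi$. The exits from $u^p\Pi$ lead to points between $u^{p-1}J$ and $u^pJ$. Since $\xi$ lies beyond $uJ$, we get $m<n$, and the word of $\tau$ begins with $u^py_l^{\pm1}$ for some $p\geq2$ and $l>m$.
\end{proof}

We exclude these words by means of the quantum symmetry, which makes the Euler form of $X$ generic.

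\begin{notation}[$R$, $\chi$, $\rho$]
Let $R=\ZZ[a_{il}\mid1\le i<l\le n]$, and let $v_1,\dots,v_n$ be the standard basis of $R^n$. Let $\chi$ be the bilinear form with $\chi(v_i,v_l)$ equal to $a_{il}$, $1$, or $0$ according as $i<l$, $i=l$, or $i>l$. Extend it to $R[t^{\pm1}]^n$. For $u\in R^n$ with $\chi(u,u)=1$, put
\[
B(u,y)=\chi(u,y)+t\chi(y,u),\qquad r_u(y)=y-B(u,y)u .
\]
Then $r_u^p(y)=y-[p]B(u,y)u$ for $p\in\ZZ$, where $[p]=(1-(-t)^p)/(1+t)$. Let $\rho$ be the representation of $\Gamma$ given by $\rho(g_j)=r_{v_j}$.
\end{notation}

\begin{lemma}\label{L:pure}
If a shift of $\gamma(P_j)$ lies in $D^b(X)$, then $\rho(\gamma)v_j\in t^NR^n$ for some $N\in\ZZ$.
\end{lemma}

\begin{proof}
Put $\Lambda_{il}=\cD Y_{il}$. Dualizing the inclusions $Y_{il}\subseteq Y_{ik}\otimes Y_{kl}$ gives associative products $\Lambda_{kl}\otimes\Lambda_{ik}\to\Lambda_{il}$ in $\cC$. By Lemma~\ref{L:untwist}, $\omega$ carries this structure to the category of the $P_i$. By Lemma~\ref{L:super}, $\Lambda_{i,i+n}\cong\one$, so $\cD\Lambda_{li}\cong\Lambda_{i-n,l}$.

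Consider complexes whose terms are sums of formal objects $M\otimes P_l$ with $M\in\cC$. A morphism $M\otimes P_i\to M'\otimes P_l$ is a morphism $M\to M'\otimes\Lambda_{il}$ in $\cC$. The formulas for $T_j^{\pm1}$ make sense for these complexes, with $M\otimes\Lambda_{il}$ in the role of $\Hom(P_i,M\otimes P_l)$, and they commute with $\omega$. Hence $\gamma(P_j)=\omega A$ for such a complex $A$, built from $\one\otimes P_j$. The coefficients of $P_i$ in $A$ form a complex $A_i$ in $\cC$. The space $\omega H^*(A_i)$ is the coefficient of $P_i$ in a minimal model of $\gamma(P_j)$.

The modules $\Lambda_{il}$ with $0<l-i<n$ are pairwise non-isomorphic fundamental modules. By Theorem~\ref{T:KKOP}(e), there is a ring homomorphism $K_0(\cC)\to R$ that sends $[\Lambda_{il}]$ to the variable indexed by the residues of $i$ and $l$. Give $P_{i-mn}$ the class $t^mv_i$ for $1\le i\le n$. Then each complex has a class in $R[t^{\pm1}]^n$, and the formulas for the twists show that $T_j^{\pm1}$ acts on classes by $r_{v_j}^{\pm1}$. So $A$ has class $\rho(\gamma)v_j$. By hypothesis, there is an $N$ such that $A_i$ is acyclic unless $1\le i+Nn\le n$. The lemma follows.
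\end{proof}

\begin{proposition}\label{P:embedded}
If $\rho(\gamma)v_j\in t^NR^n$, then $\tau=\gamma g_j\gamma^{-1}$ belongs to a distinguished basis.
\end{proposition}

\begin{proof}
Call a basis $(u_i)$ of $R^n$ {\it semiorthonormal} if its Gram matrix for $\chi$ is upper unitriangular. The move
\[
(u_k,u_{k+1})\mapsto(u',u_k),\qquad u'=u_{k+1}-\chi(u_k,u_{k+1})u_k,
\]
is a bijection on such bases. One checks that both $r_{u'}r_{u_k}$ and $r_{u_k}r_{u_{k+1}}$ send $y$ to $y-B(u_{k+1},y)u'-B(u_k,y)u_k$. So for every distinguished basis $(y_i)$ there is a semiorthonormal basis $(u_i)$ with $\rho(y_i)=r_{u_i}$. The move and its inverse change the Gram matrix by polynomial formulas. Hence the entries $a'_{il}=\chi(u_i,u_l)$, $i<l$, generate $R$, and so they are algebraically independent. We grade $R[t^{\pm1}]$ by degree in the $a'_{il}$.

Write the word of $\tau$ in this basis as $y_{k_1}^{p_1}\cdots y_{k_L}^{p_L}y_{k_{L+1}}$, where consecutive indices differ and $p_s\neq0$. Put
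\[
v=r_{u_{k_1}}^{p_1}\cdots r_{u_{k_L}}^{p_L}(u_{k_{L+1}}).
\]
The image of $1-\rho(\tau)$ spans a line that contains both $v$ and $\rho(\gamma)v_j$. Both vectors are unimodular, so they differ by a unit $\pm t^m$. Thus all coordinates of $v$ in the basis $(u_i)$ lie in $t^{N'}R$ for a single $N'$.

Apply the factors in the definition of $v$ one at a time, from the right. The factor with index $s$ changes only the coordinate of $u_{k_s}$. By descending induction on $s$, this coordinate then has strictly larger degree than all the others, and its leading form is
\[
\textstyle\prod_{s'=s}^L\bigl(-[p_{s'}]\,B(u_{k_{s'}},u_{k_{s'+1}})\bigr).
\]
If $k_r$ is the first occurrence of its index in the word, then that coordinate is not changed again. Comparing it with the coordinate of $u_{k_1}$, we conclude that
\begin{equation}\label{E:ratio}
\textstyle\prod_{s<r}[p_s]\,B(u_{k_s},u_{k_{s+1}})\quad\text{does not depend on $t$.}
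\end{equation}

Suppose that $\tau$ belongs to no distinguished basis. Use the basis given by Lemma~\ref{L:arc}, and let $r$ be the position of the letter $y_l^{\pm1}$ there. We have $[1]=1$ and $[-1]=t^{-1}$. Also $B(u_i,u_k)$ is $a'_{ik}$ for $i<k$, and is $ta'_{ki}$ for $i>k$. If the repeated block has at least two letters, the product in \eqref{E:ratio} is $t^{\pm(p-1)}$ times a monomial in the $a'_{ik}$. If the block has one letter, the product is $[p]$ or $t[-p]$ times a variable. Since $p\ge2$, each case contradicts \eqref{E:ratio}.
\end{proof}

\begin{theorem}\label{T:constr}
Every exceptional bundle $F$ on $X$ is constructive.
\end{theorem}

\begin{proof}
For $\tau=\gamma g_j\gamma^{-1}$, put $P_\tau=\gamma(P_j)$. This is well defined up to shifts, since $g_j$ generates its own centralizer and $T_jP_j$ is a shift of $P_j$. The element $\tau$ acts on $\cK$ as the twist along $P_\tau$. By \eqref{E:H}, for an exceptional pair $(E,E')$ in $D^b(X)$, the twist of $E'$ along $E$ is the left mutation of $E'$. Likewise, the inverse twist of $E$ along $E'$ is the right mutation of $E$. By induction on the number of moves, for every distinguished basis the tuple $(P_{y_1},\dots,P_{y_n})$ is, up to shifts, a collection in the braid group orbit of $(P_1,\dots,P_n)$.

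By Corollary~\ref{C:path}, $F$ is a shift of some $P_\tau$. By Lemma~\ref{L:pure} and Proposition~\ref{P:embedded}, $\tau$ belongs to a distinguished basis. So $F\cong E\langle m\rangle[r]$ for a constructive bundle $E$. The minimal complexes of $F$ and $E$ involve only $P_1,\dots,P_n$, so $m=0$. Both are sheaves, so $r=0$.
\end{proof}

\section{Proof of stability, and an example}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Part (a) follows from Theorem~\ref{T:constr} and Corollary~\ref{C:constr}.

For part (b), the first term $U$ of the Harder--Narasimhan filtration of $F$ satisfies $\Hom(U,F/U)=0$. So $U=F$, and $F$ is slope semistable. We finish as in the extended socle argument of \cite[Section~1.5]{HL}.

Let $U_0\subseteq F$ be a saturated stable subsheaf of slope $\mu(F)$. It is reflexive. Call a semistable sheaf of slope $\mu(F)$ {\it isotypic} if all its Jordan--H\"older factors have double dual $U_0$. Choose a saturated isotypic subsheaf $U\subseteq F$ of maximal rank. The image of a nonzero map $U\to F/U$ would be isotypic, and its preimage in $F$ would be isotypic of larger rank. So $\Hom(U,F/U)=0$, and $U=F$ by part (a).

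Thus $F$ has a stable quotient $Q$ with $Q^{**}\cong U_0$. The composite $F\to Q\to U_0\to F$ is nonzero, so it is an automorphism. Hence $U_0=F$, and $F$ is stable.
\end{proof}

We close by comparing the quantum symmetry with the classical one.

\begin{example}\label{E:syz}
Let $F$ be the kernel of $S^2V\otimes\cO\to\cO(2)$. It is constructive: move $\cO(1)$ to the right of $\cO(2)$, and then mutate $\cO(2)$ through $\cO$. The Euler sequence gives an $SL_n$-equivariant exact sequence
\[
0\to S^2(\Omega^1(1))\to F\to\Omega^1(2)\to0 .
\]
So $F$ is reducible as a homogeneous bundle. By the proof of Corollary~\ref{C:constr}, it has no nonzero proper $U_q$-equivariant subsheaf. Proposition~\ref{P:inv} therefore predicts a nonzero map $S^2(\Omega^1(1))\to\Omega^1(2)$, and contraction with a nonzero vector field is such a map.
\end{example}

\end{document}
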